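# Kakutani's theorem for nonlinear stochastic heat equations and fractional Brownian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the probability that a uniformly elliptic system of nonlinear stochastic heat equations hits a compact set is comparable, from above and from below, to the Riesz capacity of that set. The result holds in every space dimension, with Hölder diffusion coefficient and bounded measurable drift. It characterizes the compact polar sets and is new even for the linear equation. The same method proves the corresponding theorem for fractional Brownian motion and other strongly locally nondeterministic Gaussian fields, and settles a conjecture of Hakiki, Lee and Xiao.

## 1. Introduction

Kakutani's theorem says that Brownian motion hits a compact set with positive probability exactly when the set has positive capacity. Extending it to SPDEs is a principal motivation for density estimates such as the Gaussian bounds of E. Nualart and Quer-Sardanyons [NQ]. For the stochastic heat equation, such estimates have given one sufficient condition and a different necessary condition. We close this gap.

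For a nonincreasing lower semicontinuous kernel $K$, put
$$I_K(\mu)=\iint K(|a-a'|)\,\mu(da)\mu(da'),\qquad \operatorname{Cap}_K(A)=\Big(\inf_{\mu(A)=1} I_K(\mu)\Big)^{-1},$$
where $\mu$ ranges over probability measures. We write $\operatorname{Cap}_s$ when $K(r)$ is $r^{-s}$ (for $s>0$), $1+\log_+(1/r)$ (for $s=0$), or $1$ (for $s<0$). A *box* is a product of nondegenerate compact intervals.

### 1.1 Stochastic heat equations

Consider the $\mathbb R^d$-valued equation
$$\partial_tu=\Delta u+b(u)+\sigma(u)\dot W,\qquad t>0,\ x\in\mathbb R^k,\qquad u(0,\cdot)=u_0. \tag{1.1}$$
The $d$ components of $\dot W$ are independent Gaussian noises, white in time, with spatial covariance $f$. Either $f(x)=|x|^{-\beta}$ with $0<\beta<\min(2,k)$, or $k=\beta=1$ and $f$ is the Dirac mass (space-time white noise). Set
$$H=1-\beta/2,\qquad Q=(k+2)/H.$$
Thus $Q=6$ for space-time white noise. We assume:

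**(H)** The functions $u_0$ and $b$ are bounded and Borel. The function $\sigma:\mathbb R^d\to\mathbb R^{d\times d}$ is bounded and Hölder continuous of some order $\alpha\in(0,1]$, and $\sigma\sigma^{\mathsf T}$ is uniformly positive definite.

A *solution* is any predictable mild solution, in the sense of Walsh and Dalang [D], for a complete filtration $(\mathcal F_t)$ with respect to which $W$ is a noise. We use its version that is continuous for $t>0$. Uniqueness is not needed.

**Theorem 1.** *Assume (H), and let $u$ be a solution. For every box $T\subset(0,\infty)\times\mathbb R^k$ and every $M>0$, there is $C$ such that, for all compact $A\subset[-M,M]^d$,*
$$C^{-1}\operatorname{Cap}_{d-Q}(A)\le \mathbb P\{u(T)\cap A\neq\emptyset\}\le C\operatorname{Cap}_{d-Q}(A).$$

So a compact set is polar (almost surely never hit) if and only if $\operatorname{Cap}_{d-Q}(A)=0$. In particular, points are polar if and only if $d\ge Q$. For $d>Q$, compact sets of finite Hausdorff measure $\mathcal H_{d-Q}$ are polar, since they have zero capacity.

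### 1.2 Gaussian fields

Let $X:\mathbb R^N\to\mathbb R^d$ be a continuous centered Gaussian field with i.i.d. coordinates and stationary increments, with covariance
$$\mathbb E X_1(z)X_1(z')=\int(e^{iz\cdot\xi}-1)(e^{-iz'\cdot\xi}-1)\,F(d\xi).$$
Let $\psi$ be continuous and nondecreasing on $[0,\delta_0]$, positive except at $0$, and regularly varying at $0$ with index $H\in(0,1)$. As in [HLX], assume that $\operatorname{Var}X_1(z)>0$ for $z\ne0$, and that
$$\|X_1(z)-X_1(z')\|_2\le C\psi(|z-z'|)\qquad (|z-z'|\le\delta_0), \tag{1.2}$$
$$\operatorname{Var}\big(X_1(z)\mid X_1(z'):r\le|z-z'|\le\delta_0\big)\ge c\,\psi(r)^2\qquad(0<r\le|z|\wedge\delta_0). \tag{1.3}$$
Fractional Brownian motion satisfies these conditions with $\psi(r)=r^H$. Define
$$K_\psi(r)=1+\int_0^{\delta_0}\mathbf 1_{\{\psi(s)>r\}}\frac{s^{N-1}}{\psi(s)^d}\,ds.$$

**Theorem 2.** *For every box $T\subset\mathbb R^N\setminus\{0\}$ and every $M>0$, there is $C$ such that, for all compact $A\subset[-M,M]^d$,*
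$$C^{-1}\operatorname{Cap}_{K_\psi}(A)\le\mathbb P\{X(T)\cap A\ne\emptyset\}\le C\operatorname{Cap}_{K_\psi}(A).$$
*For fractional Brownian motion, this capacity is comparable to $\operatorname{Cap}_{d-N/H}$.*

Taking $A$ to be a point shows that points are polar if and only if $\int_0^{\delta_0}s^{N-1}\psi(s)^{-d}ds=\infty$. This was conjectured in [HLX].

### 1.3 Previous results

Two-sided capacity estimates are known for the Brownian sheet (Khoshnevisan and Shi [KS]) and for hyperbolic equations driven by it (Dalang and E. Nualart [DN]). Those proofs use multiparameter martingales. For the fields considered here, the best upper bounds used Hausdorff measure:

| Field | Lower bound | Upper bound |
|---|---|---|
| Linear heat equation [DKN1, BLX] | $\operatorname{Cap}_{d-Q}$ | $\mathcal H_{d-Q}$ |
| Nonlinear systems, smooth coefficients | $\operatorname{Cap}_{d-Q}$ [DP1, DP2] | $\mathcal H_{d-Q-\varepsilon}$ [DKN2, DKN3] |
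| Independent copies of a scalar nonlinear equation, white noise | as above | $\mathcal H_{d-6}$ [DNP] |
| Fractional Brownian motion [X, BLX] | $\operatorname{Cap}_{d-N/H}$ | $\mathcal H_{d-N/H}$ |

Polarity of points in the critical dimension was proved for Gaussian fields in [MT, DMX1, HLX]. For nonlinear equations with $d=6$, [DMX2] proves that almost every point is polar, and the preprint [LX] addresses all points. As noted in [HLX], polar sets had not been characterized for Gaussian fields beyond the Brownian sheet.

The main new results are the capacity upper bounds in both theorems. The lower bound in Theorem 1 is new for nonsmooth coefficients.

### 1.4 Method

The classical proof of the upper bound stops the process when it hits $A$ and shows that it then spends enough time near $A$. For our fields, the hitting point may be exceptional: its past may push the field away from $A$ at some scales. We prove a conditional density lower bound at the remaining, *good*, scales. We then group scales by their contribution to the equilibrium potential and show that bad scales cannot carry most of that potential. This grouping is the main new idea.

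The dyadic form of the energy comes from [BP, PP]. Good and bad scales appear, in a different way, in Talagrand's covering argument [T]. Our density estimates follow the conditional approximation scheme of [KH, NQ]. We replace Malliavin calculus by an iteration, in the spirit of the parametrix method, of the frozen-coefficient approximation of [FP].

**Notation.** Throughout, $r_m=2^{-m}$ and $z=(t,x)$, where $t$ is the first coordinate. We write $\|\cdot\|_{p|\mathcal G}$ for a conditional $L^p$ norm. The constants $c,C$ never depend on $A$ or on scale indices.

## 2. A criterion for capacity estimates

Let $X$ be a continuous $\mathbb R^d$-valued field on a compact set $T'$ containing a box $T$. Let $(\mathcal F_t)$ be a filtration such that $X(t,x)$ is $\mathcal F_t$-measurable for $(t,x)\in T$.

Put $\mathbb B=[-M-1,M+1]^d$. A *cube of level $m$* is a half-open dyadic cube of side $r_m$ contained in $\mathbb B$. Fix $m_0\ge0$ and positive numbers $(v_m)_{m\ge m_0}$ with $v_{m+1}\le v_m/2$. Define
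$$\gamma_m=v_mr_m^{-d},\qquad K(r)=1+\sum_{m\ge m_0:\ r<r_m}\gamma_m.$$
If $n\ge m_0$ is the first index with $r_n\le r$, then $\gamma_n\le CK(r)$. Hence
$$K(r/2)\le CK(r),\qquad \sum_{m\ge m_0:\ r_m\le r}v_m\le Cr^dK(r). \tag{2.1}$$

For each $z=(t,x)\in T$ and $m\ge m_0$, suppose we are given an event $\{z\text{ is }m\text{-good}\}\in\mathcal F_t$. On its complement we call $z$ *$m$-bad*. Consider three conditions.

**(A)** For $z\in T'$, the vector $X(z)$ has a density bounded by $C$.

**(B)** For each $z\in T$ there are disjoint Borel sets $\Gamma_m(z)\subset T'$, $m\ge m_0$, of measure at least $cv_m$, with the following property. If $z'\in\Gamma_m(z)$, $D$ is a cube of level $m$, and $B\subset D$ is Borel, then
$$\mathbb P(X(z')\in B\mid\mathcal F_t)\ge c\,r_m^{-d}|B|\quad\text{on }\{X(z)\in D,\ z\text{ is }m\text{-good}\}.$$

**(C)** Let $T_0\subset T$ be finite, let $D$ be a cube of level $n\ge m_0$, and let $S\subset\{m_0,\dots,n\}$, possibly empty. Let $E(D,S)$ be the event that some $z\in T_0$ has $X(z)\in D$ and is $m$-bad for at least $|S|/2$ indices $m\in S$. Then, with $C$ independent of $T_0$, $D$ and $S$,
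$$\mathbb P(E(D,S))\le C\gamma_n^{-1}e^{-|S|}.$$

**Proposition 3.** *Under (A)–(C), $\mathbb P\{X(T)\cap A\neq\emptyset\}\le C\operatorname{Cap}_K(A)$ for all compact $A\subset[-M,M]^d$.*

*Proof.* Assume $A\neq\emptyset$. Let $A_n$ be the union of the cubes of level $n$ whose closures meet $A$. It is a neighborhood of $A$, and $\overline{A_n}\downarrow A$. Weak compactness and lower semicontinuity of the energy give $\operatorname{Cap}_K(\overline{A_n})\downarrow\operatorname{Cap}_K(A)$. By continuity of $X$, it suffices to prove
$$\mathbb P\{X(T_0)\cap A_n\neq\emptyset\}\le C\operatorname{Cap}_K(\overline{A_n}) \tag{2.2}$$
uniformly in $n\ge m_0$ and finite $T_0\subset T$.

*Step 1: an equilibrium measure.* Among probability measures on $A_n$ with constant density on each cube of level $n$, let $\mu$ minimize
$$\mathcal E(\mu)=\sum_{m=m_0}^n\gamma_m\sum_{D\text{ of level }m}\mu(D)^2.$$
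Points at distance less than $r_m$ lie in equal or adjacent cubes of level $m$. Therefore
$$I_K(\mu)\le1+3^d\sum_{m\ge m_0}\gamma_m\sum_{D\text{ of level }m}\mu(D)^2\le C\mathcal E(\mu).$$
For the last inequality, the term of level $m>n$ is $v_m/v_n$ times the term of level $n$, and the term of level $m_0$ is bounded below.

Put $\nu=8\mu/\mathcal E(\mu)$. Its total mass satisfies $|\nu|\le C\operatorname{Cap}_K(\overline{A_n})$. Give a cube $D$ of level $m\in[m_0,n]$ the weight $w(D)=\gamma_m\nu(D)$, and let $D_m(a)$ be the cube of level $m$ containing $a$. The first-order condition at the minimizer gives
$$\sum_{m=m_0}^nw(D_m(a))\ge8\qquad(a\in A_n). \tag{2.3}$$

*Step 2: removing bad scales.* A cube has *class* $0$ if $w(D)\ge1$, and class $i\ge1$ if $2^{-i}\le w(D)<2^{1-i}$. Cubes of weight zero are ignored. For $D$ of class $i$, let $S(D)$ be the set of levels of the class $i$ cubes containing $D$, including $D$ itself. Call $|S(D)|$ the *rank* of $D$.

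Distinct cubes of the same class and rank are disjoint. A cube of class $i$ and level $m$ satisfies $\gamma_m^{-1}\le2^i\nu(D)$. So (C) gives
$$\sum_{D\text{ of class }i\text{ and rank }\ell}\mathbb P\big(E(D,S(D))\big)\le C2^ie^{-\ell}|\nu|.$$
Let $E^*$ be the union of the following events:

- $E(D,\emptyset)$, for $D$ of class $0$ and rank $1$;
- $E(D,S(D))$, for $D$ of class $i\ge1$ and rank at least $i$.

Then
$$\mathbb P(E^*)\le C|\nu|\Big(1+\sum_{i\ge1}\sum_{\ell\ge i}2^ie^{-\ell}\Big)\le C|\nu|.$$

Suppose that $E^*$ fails and that $X(z)\in A_n$ for some $z\in T_0$. Then $X(z)$ lies in no cube of class $0$. Let $n_i$ be the number of class $i$ cubes containing $X(z)$. If $n_i\ge i$, the smallest of them has rank at least $i$, so $z$ is good at more than half of their levels. In every case, $z$ is good at no fewer than $(n_i-i)/2$ of these levels. By (2.3), $\sum_i2^{-i}n_i\ge4$. Hence
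$$\sum_{m\le n:\ z\text{ is }m\text{-good}}w\big(D_m(X(z))\big)\ge\sum_{i\ge1}2^{-i}\,\frac{n_i-i}2\ge1. \tag{2.4}$$

*Step 3: stopping.* Order $T_0$ so that the time coordinate is nondecreasing. Let $E_z\in\mathcal F_t$ be the event that $z=(t,x)$ is the first point for which $X(z)\in A_n$ and the left side of (2.4) is at least $1$.

Let $h$ be the density of $\nu$, and put $Z=\int_{T'}h(X(z'))\,dz'$. By (A), $\mathbb EZ\le C|\nu|$. Integrating (B) over the disjoint sets $\Gamma_m(z)$ gives
$$\mathbb E[Z;E_z]\ge c\,\mathbb E\Big[\sum_{m\le n:\ z\text{ is }m\text{-good}}\gamma_m\nu\big(D_m(X(z))\big);\,E_z\Big]\ge c\,\mathbb P(E_z).$$
The events $E_z$ are disjoint, so $\sum_z\mathbb P(E_z)\le C|\nu|$. By Step 2, the event in (2.2) is contained in $E^*\cup\bigcup_zE_z$. This proves (2.2). ∎

For the lower bound we use the standard second moment method, under two further conditions.

**(D)** For $z$ in a subset of $T$ of positive measure, $X(z)$ has a density at least $c$ on $\mathbb B$.

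**(E)** Up to a null set, $T^2$ is a union of sets $P_m$, $m\ge m_0$, of measure at most $Cv_m$. For $(z,z')\in P_m$, the pair $(X(z),X(z'))$ has a density at most $C(r_m+|a-a'|)^{-d}$ on $\mathbb B^2$.

**Lemma 4.** *Under (D) and (E), $\mathbb P\{X(T)\cap A\neq\emptyset\}\ge c\operatorname{Cap}_K(A)$ for all compact $A\subset[-M,M]^d$.*

*Proof.* Let $\mu$ be a probability measure on $A$ of finite energy. Let $h$ be its convolution with the uniform density on $B(0,\varepsilon)$, where $\varepsilon<1$. Put $Z=\int_Th(X(z))\,dz$. By (D), $\mathbb EZ\ge c$. By (2.1), $\sum_mv_m(r_m+r)^{-d}\le CK(r)$, so (E) gives $\mathbb EZ^2\le CI_K(h\,da)$.

The average of $K(|\cdot|)$ over $B(a,2\varepsilon)$ is at most $CK(|a|)$. This follows from the first inequality in (2.1) if $|a|\ge4\varepsilon$, and from the second otherwise. Thus $\mathbb EZ^2\le CI_K(\mu)$, and Cauchy–Schwarz gives $\mathbb P(Z>0)\ge c/I_K(\mu)$.

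On $\{Z>0\}$, the compact set $X(T)$ comes within $\varepsilon$ of $A$. Let $\varepsilon\to0$ and optimize over $\mu$. ∎

## 3. Proof of Theorem 2

For $z,z_0\in T$, put $\pi_{z_0}(z)=\mathbb E[X_1(z)X_1(z_0)]/\operatorname{Var}X_1(z_0)$. By subdividing $T$, we may assume that $\pi_{z_0}(z)\in[1/2,2]$ and $\operatorname{diam}T\le\frac12\min(\delta_0,\operatorname{dist}(0,T))$.

For large $m$, choose $\rho_m$ with $\psi(\rho_m)=r_m$. Regular variation gives $\rho_{m+1}/\rho_m\to2^{-1/H}$. Take $\eta\in(0,1)$ small and $m_0$ so large that
$$c\le\rho_{m+1}/\rho_m\le2^{-1-\eta}\quad(m\ge m_0),\qquad 6\rho_{m_0}\le\min(\delta_0,\operatorname{dist}(0,T)).$$
Set $v_m=\rho_m^N$. Splitting the integral defining $K_\psi$ at the points $\rho_m$ shows that $K\asymp K_\psi$. Let $T'$ be the closed $2\rho_{m_0}$-neighborhood of $T$, and let $\mathcal F_t=\sigma(X(s,y):(s,y)\in T,\ s\le t)$.

**Conditions (A), (D) and (E).** The variance is bounded above and below on $T'$, which gives (A) and (D). Given $X(z)=a$, the vector $X(z')$ is Gaussian with mean $\pi_z(z')a$. By (1.2) and (1.3), its variance is comparable to $\psi(|z-z'|)^2$, and $|\pi_z(z')-1|\le C\psi(|z-z'|)$. This gives (E) with $P_m=\{\rho_{m+1}<|z-z'|\le\rho_m\}$, where more distant pairs are added to $P_{m_0}$.

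**Condition (B).** Put
$$\Gamma_m(z)=\{(t',x'):\rho_m/2<t'-t\le\rho_m,\ |x'-x|\le\rho_m\}.$$
For a constant $L$ chosen below, call $z$ $m$-good if $|\mathbb E[X(z')\mid\mathcal F_t]-X(z)|\le Lr_m$ for all $z'$ in a fixed countable dense subset of $\Gamma_m(z)$. By $L^2$-continuity, on this event the bound holds almost surely for each $z'\in\Gamma_m(z)$. By (1.2) and (1.3), the conditional variance of $X_1(z')$ is comparable to $r_m^2$. This gives (B).

**Condition (C).** Let
$$\Omega_m(z)=r_m^{-1}\sup_{|z'-z|\le2\rho_m}|X(z')-X(z)|.$$
If $z$ is $m$-bad, symmetry of the conditional Gaussian law gives $\mathbb P(\Omega_m(z)>L\mid\mathcal F_t)\ge1/2$.

Suppose $S\neq\emptyset$, and stop at the first point of $T_0$, in time order, that realizes $E(D,S)$. At that point, the proportion of $m\in S$ with $\Omega_m(z)>L$ has conditional mean at least $1/4$. It is therefore at least $1/8$ with conditional probability at least $1/8$. Thus
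$$\mathbb P(E(D,S))\le8\,\mathbb P\Big\{\exists z\in T:\ X(z)\in D,\ \sum_{m\in S}\Omega_m(z)\ge L|S|/8\Big\}. \tag{3.1}$$
This also holds for $S=\emptyset$.

Cover $T$ by at most $C/v_n$ balls $B(z_0,\rho_n)$ with $z_0\in T$, and fix one of them. For a function $h$, put
$$\omega_m(h)=r_m^{-1}\sup_{|z-z_0|\le3\rho_m}|h(z)-h(z_0)|.$$
For $z$ in the ball and $m\le n$, we have $\Omega_m(z)\le2\omega_m(X)$. Dudley's entropy bound gives
$$\mathbb E\omega_m(X)\le C\sum_{j\ge0}2^{-j}\sqrt{1+j}\le C.$$

We claim that every $h$ in the Cameron–Martin space of $X$ satisfies
$$\sum_{m\ge m_0}\omega_m(h)^2\le C\|h\|^2. \tag{3.2}$$
Write $h(z)=\int(e^{iz\cdot\xi}-1)g(\xi)F(d\xi)$ with $\|g\|_{L^2(F)}=\|h\|$. Averaging the square of (1.2) over a ball of radius $\rho_j$ gives
$$\int\min(1,\rho_j^2|\xi|^2)\,F(d\xi)\le Cr_j^2.$$
Let $g_j$ be the $L^2(F)$ norm of $g$ on the shell $\rho_j^{-1}\le|\xi|<\rho_{j+1}^{-1}$. Cauchy–Schwarz on each shell and on the remaining central ball gives
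$$\omega_m(h)\le C\frac{\rho_m}{r_m}\|h\|+C\sum_{j\ge m_0}\frac{r_j}{r_m}\min\Big(1,\frac{\rho_m}{\rho_j}\Big)g_j\le C2^{-\eta m}\|h\|+C\sum_{j\ge m_0}2^{-\eta|j-m|}g_j.$$
Young's convolution inequality proves (3.2).

Write $X=X^\perp+\pi_{z_0}X(z_0)$, where $X^\perp$ is independent of $X(z_0)$ and vanishes at $z_0$. The function $\pi_{z_0}$ has bounded Cameron–Martin norm. Also $\mathbb E\omega_m(X^\perp)\le C$, and the Cameron–Martin unit ball of $X^\perp$ is contained in that of $X$. By (3.2), the seminorm
$$\Xi=\sum_{m\in S}\omega_m(X^\perp)+|S|^{1/2}\omega_n(X^\perp)$$
has mean at most $C|S|$ and Cameron–Martin Lipschitz constant at most $C|S|^{1/2}$. Gaussian concentration gives a constant $L'$ with $\mathbb P(\Xi\ge L'|S|)\le e^{-2|S|}$. It also bounds every moment of $\omega_n(X^\perp)$, uniformly in $n$.

Let $a$ be the center of $D$. Suppose $X(z)\in D$ for some $z\in T\cap B(z_0,\rho_n)$. The identity
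$$\pi_{z_0}(z)(X(z_0)-a)=X(z)-a-X^\perp(z)+(1-\pi_{z_0}(z))a$$
shows that $|X(z_0)-a|\le Cr_n(1+\omega_n(X^\perp))$. Applying (3.2) to $\pi_{z_0}$, we then obtain $\sum_{m\in S}\omega_m(X)\le C(\Xi+|S|)$. So for $L$ large, the event in (3.1), restricted to our ball, also forces $\Xi\ge L'|S|$. By independence, (A) and Cauchy–Schwarz, its probability is at most
$$Cr_n^d\,\mathbb E\big[(1+\omega_n(X^\perp))^d;\ \Xi\ge L'|S|\big]\le Cr_n^de^{-|S|}.$$
Summing over the balls proves (C). Proposition 3 and Lemma 4 now give Theorem 2. ∎

## 4. A weighted density lemma

The following lemma replaces the Gaussian calculations in the nonlinear case.

Let $(\mathcal G_j)_{j\ge m}$ be a filtration, where $m\ge0$. Let $X_j\in\mathbb R^{d'}$ be adapted. Let $A_j$ be adapted symmetric matrices with eigenvalues in $[\lambda,1/\lambda]$. Let $\theta_j\ge0$ be numbers with finite sum $\Theta$, and let $\kappa>0$. Assume the following for all $j\ge m$ and $p\ge2$.

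**(a)** $\|X_{j+1}-X_j\|_{p|\mathcal G_j}\le C_pr_j$.

**(b)** There is a $\mathcal G_{j+1}$-measurable $\xi_j$, with conditional law $\mathcal N(0,\frac34r_j^2A_j)$ given $\mathcal G_j$, such that
$$\delta_j:=r_j^{-1}|X_{j+1}-X_j-\xi_j|+|A_{j+1}-A_j|$$
satisfies $\|(\delta_j-\theta_j)_+\|_p\le C_p\kappa r_j^\alpha$.

**(c)** The weights $\Lambda_j\ge0$ satisfy $\Lambda_m\in L^2(\mathcal G_m)$ and $\Lambda_{j+1}=\Lambda_jw_j$. Here $w_j\ge1$ is $\mathcal G_{j+1}$-measurable and $\|w_j-1\|_{2|\mathcal G_j}\le\theta_j$.

Write $X_\infty$ and $\Lambda_\infty$ for the almost sure limits. Let $g_j$ be the density of $\mathcal N(X_j,r_j^2A_j)$, and put
$$\varphi_j(a)=r_j^{-d'}\prod_{i=1}^{d'}\big(1+|X_j^i-a^i|/r_j\big)^{-2},\qquad\Phi_j=\sup_a\mathbb E[\Lambda_j\varphi_j(a)].$$

**Lemma 5.** *Let $q=4d'/\alpha$. The following hold with constants depending only on $d'$, $\lambda$, $\alpha$ and $(C_p)$.*

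*(i) We have*
$$\sup_{j\ge m}\Phi_j\le Ce^{C\Theta}\big(\Phi_m+\kappa^qr_m^{d'}\|\Lambda_m\|_2\big).$$
*The measure $\mathbb E[\Lambda_\infty;X_\infty\in da]$ has a density bounded by $C\sup_j\Phi_j$.*

*(ii) If $m=0$, $\Theta=0$ and $\kappa\le1$, the density of $X_\infty$ differs from $\mathbb Eg_0$ by at most $C\kappa^{1/2}$ almost everywhere.*

*Proof.* Let $\tilde g_j$ be the density of $\mathcal N(X_j+\xi_j,r_{j+1}^2A_j)$. Since covariances add,
$$\mathbb E[\tilde g_j(a)\mid\mathcal G_j]=g_j(a).$$
Put $R_j=(1+|X_{j+1}-X_j|/r_j+|\xi_j|/r_j)^{2d'}$, so that $\|R_j\|_{2|\mathcal G_j}\le C$. The Gaussian density and its derivatives in mean and covariance decay rapidly. The mean value theorem therefore gives
$$g_{j+1}\le CR_j\varphi_j,\qquad|g_{j+1}-\tilde g_j|\le C(\delta_j\wedge1)R_j\varphi_j.$$
Also $\|\Lambda_j\|_2\le e^\Theta\|\Lambda_m\|_2$. Now use the decomposition
$$\Lambda_{j+1}g_{j+1}=\Lambda_j\tilde g_j+\Lambda_j(g_{j+1}-\tilde g_j)+\Lambda_j(w_j-1)g_{j+1}.$$
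For any $\varepsilon_j>0$, split the middle term according to whether $\delta_j\le\theta_j+\varepsilon_j$. Cauchy–Schwarz and $\varphi_j\le r_j^{-d'}$ give, uniformly in $a$,
$$\big|\mathbb E[\Lambda_{j+1}g_{j+1}(a)]-\mathbb E[\Lambda_jg_j(a)]\big|\le C(\theta_j+\varepsilon_j)\Phi_j+Ce^\Theta\|\Lambda_m\|_2\,r_j^{-d'}\,\mathbb P(\delta_j>\theta_j+\varepsilon_j)^{1/2}. \tag{4.1}$$

For (i), take $\varepsilon_j=r_j^{\alpha/2}$. Markov's inequality with $p=2q$ bounds the last term by $Ce^\Theta\|\Lambda_m\|_2\kappa^qr_j^{d'}$. Since $g_j$ gives mass at least $c$ to $B(X_j,r_j)$,
$$\varphi_j(a)\le C\int g_j(a-r_jy)\prod_i(1+|y^i|)^{-2}\,dy.$$
Hence $\Phi_j\le C\sup_a\mathbb E[\Lambda_jg_j(a)]$. Summing (4.1) and using $g_m\le C\varphi_m$, we get
$$\Phi_n\le C\Phi_m+Ce^\Theta\kappa^qr_m^{d'}\|\Lambda_m\|_2+C\sum_{j=m}^{n-1}(\theta_j+\varepsilon_j)\Phi_j.$$
The discrete Gronwall inequality gives the first assertion. For continuous compactly supported $h\ge0$, we have $\int h\varphi_j\to2^{d'}h(X_\infty)$. Fatou's lemma gives the second assertion.

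For (ii), take $\Lambda_j=1$, so that $\Phi_j\le C$ by (i). Use (4.1) with $\varepsilon_j=\kappa^{1/2}r_j^{\alpha/2}$ and the same $p$. Summing gives $|\mathbb Eg_n-\mathbb Eg_0|\le C\kappa^{1/2}$. Finally, $\mathbb Eg_n(a)\,da$ converges weakly to the law of $X_\infty$. ∎

## 5. The upper bound in Theorem 1

Put $\rho_m=2^{-m/H}$ and $v_m=\rho_m^{k+2}=2^{-mQ}$. On bounded sets, $K$ is then comparable to the kernel of $\operatorname{Cap}_{d-Q}$. Define
$$\Gamma_m(z)=\{(t',x'):\rho_{m+1}^2<t'-t\le\rho_m^2,\ |x'-x|\le\rho_m\},$$
$$O_m(z)=1+\sup_{y\in\mathbb R^k}\frac{|u(t,y)-u(t,x)|}{r_m(1+|y-x|/\rho_m)}.$$
Let $T'\subset(0,\infty)\times\mathbb R^k$ be a box containing $T$ and all $\Gamma_m(z)$ with $z\in T$ and $m\ge0$. We call $z$ *$m$-good* if $O_m(z)\le L$, for a constant $L$ chosen in §5.4.

### 5.1 Moment estimates

Let $G$ be the heat kernel and put $q_0=2k/(2k-\beta)$. For deterministic $h$ and predictable $Z$, the Burkholder, Minkowski and Hardy–Littlewood–Sobolev inequalities give
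$$\Big\|\iint hZ\,dW\Big\|_p^2\le C_p\int\big\|h(s,\cdot)\,\|Z(s,\cdot)\|_p\big\|_{L^{q_0}}^2\,ds. \tag{5.1}$$
For white noise, $q_0=2$ and the Hardy–Littlewood–Sobolev inequality is not needed. By scaling,
$$\big\|(1+|\cdot|/\sqrt s)^2\,\partial_s^i\nabla^lG_s\big\|_{L^{q_0}}^2=C_{i,l}\,s^{H-1-2i-l}. \tag{5.2}$$
For $t\ge s$, define
$$V_{s,s'}(t,x)=\int_s^{s'\wedge t}\!\!\int G_{t-r}(x-y)\big[\sigma(u(r,y))W(dr,dy)+b(u(r,y))\,dy\,dr\big].$$
On bounded time intervals, (5.1) and (5.2) give the standard estimates
$$\begin{aligned}
\|V_{s,s'}(t,x)\|_p&\le C_p(t-s)^{H/2},\\
\|V_{s,s'}(t,x)-V_{s,s'}(t',x')\|_p&\le C_p\big(|t-t'|^{1/2}+|x-x'|\big)^H,\\
\|\partial_t^i\nabla^lV_{s,s'}(t,x)\|_p&\le C_{p,i,l}(t-s)^{H/2}(t-s')^{-i-l/2}\qquad(t>s').
\end{aligned} \tag{5.3}$$
They use only the boundedness of $\sigma$ and $b$. They also hold conditionally on $\mathcal F_s$, as one sees by multiplying the integrands by $\mathbf 1_E$ with $E\in\mathcal F_s$.

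For $s\le t$, set
$$U_s(t,x)=G_t*u_0(x)+V_{0,s}(t,x)=G_{t-s}*u(s,\cdot)(x).$$
The second equality is the stochastic Fubini theorem.

### 5.2 Decomposition into time slabs

Put $\eta=\frac12\min(\frac12,\frac1H-1)$. Fix $z_0=(t_0,x_0)\in T$ and $n\in\{0,1,\dots,\infty\}$. With $\rho_\infty=0$, let
$$s_j=t_0(1-\rho_j^2),\qquad\mathcal G_j=\mathcal F_{s_j},\qquad R=[t_0,t_0+\rho_n^2]\times\overline B(x_0,\rho_n).$$

**Lemma 6.** *There are variables $Y_j\ge1$, indexed by the integers $0\le j\le n$, such that $\|Y_j\|_{p|\mathcal G_j}\le C_p$ and $Y_j$ is $\mathcal G_{j+1}$-measurable for $j<n$. Almost surely, for all $z\in R$ and all integers $0\le m\le n$,*
$$O_m(z)+r_m^{-1}|u(z)-U_{s_m}(z_0)|\le C\sum_j2^{-2\eta|j-m|}Y_j. \tag{5.4}$$

*Proof.* Put $V_j=V_{s_j,s_{j+1}}$ for $j<n$. If $n$ is finite, put $V_n=V_{s_n,\infty}$. Then $u=G_t*u_0+\sum_jV_j$ for $t\in[t_0,t_0+\rho_n^2]$. When $n=\infty$, we use this identity only at countably many points, which suffices by continuity. Define
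$$Y_j=1+\sup_{t\in[t_0,t_0+\rho_j^2],\ y\in\mathbb R^k}\frac{\big(|V_j|+\rho_j|\nabla V_j|+\rho_j^2|\partial_tV_j|\big)(t,y)}{r_j(1+|y-x_0|/\rho_j)^{H/2}},$$
omitting the derivative terms when $j=n$.

Divide space into cells of side $\rho_j$. On each cell, the supremum of the numerator has conditional $L^p$ norm at most $C_pr_j$. This follows from (5.3) by rescaling and Kolmogorov's criterion. Since $\sum_{\iota\in\mathbb Z^k}(1+|\iota|)^{-pH/2}<\infty$ for large $p$, the moment bounds follow.

Let $z=(t,x)\in R$ and $|y-x|=\zeta\rho_m$. For $j<m$, use the gradient bound if $|y-x|\le\rho_j$, and the bound on $V_j$ otherwise. This gives
$$|V_j(t,y)-V_j(t,x)|\le CY_jr_j\,\zeta\rho_m/\rho_j\le CY_jr_m2^{-2\eta(m-j)}\zeta.$$
For $j\ge m$,
$$|V_j(t,y)|+|V_j(t,x)|\le CY_jr_j(1+\zeta\rho_m/\rho_j)^{H/2}\le CY_jr_m2^{-(j-m)/2}(1+\zeta).$$
The term $G_t*u_0$ is Lipschitz for $t$ bounded away from $0$. Summing over $j$ bounds $O_m(z)$.

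Finally, $u(z)-U_{s_m}(z_0)$ is an increment of $G_t*u_0$ plus
$$\sum_{j<m}(V_j(z)-V_j(z_0))+\sum_{j\ge m}V_j(z).$$
The same estimates apply, using also the bound on $\partial_tV_j$. ∎

### 5.3 Density estimates

Given $z'=(t',x')$ and a starting time $t<t'$, put $\tau=t'-t$ and choose a unit $\varrho\asymp\tau^{H/2}$. The *chain for $z'$ started at $t$* is
$$s_j=t'-\tau\rho_j^2,\qquad\mathcal G_j=\mathcal F_{s_j},\qquad X_j=U_{s_j}(z')/\varrho.$$
Its limit is $X_\infty=u(z')/\varrho$. With $\sigma_j=\sigma(u(s_j,x'))$, set
$$\xi_j=\varrho^{-1}\sigma_j\int_{s_j}^{s_{j+1}}\!\!\int G_{t'-s}(x'-y)W(ds,dy),\qquad A_j=c_0\tau^H\varrho^{-2}\sigma_j\sigma_j^{\mathsf T}.$$
Here $c_0\tau^H$ is the variance of a coordinate of $\int_0^\tau\!\int G_s\,dW$. So $\xi_j$ has the conditional law required in (b). Condition (a) follows from (5.3).

Suppose that, for some $\kappa\ge\varrho^\alpha$ and all $j$, $y$ and $s\in[s_j,s_{j+1}]$,
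$$\|\sigma(u(s,y))-\sigma_j\|_p\le C_p\kappa r_j^\alpha\Big(1+\frac{|y-x'|}{\sqrt\tau\rho_j}\Big)^2. \tag{5.5}$$
Then $\|\delta_j\|_p\le C_p\kappa r_j^\alpha$, so (b) holds. Indeed, (5.5) controls $A_{j+1}-A_j$, and together with (5.1) and (5.2) it controls the stochastic error. The drift contributes at most $C\tau\rho_j^2/(\varrho r_j)\le C(\varrho r_j)^\alpha$.

For $z'\in T'$, the *full chain* is the one with $t=0$ and $\varrho=1$. It satisfies (5.5) with $\kappa=1$. For $j=0$ this holds because $\sigma$ is bounded. For $j\ge1$ it follows from (5.3) and the smoothness of $G_s*u_0$. Lemma 5(i) with $\Lambda_j=1$ therefore proves **(A)**.

**Proposition 7.** *Let $z=(t,x)\in T$ and $z'\in\Gamma_m(z)$. Given $\mathcal F_t$, the vector $u(z')$ has a density $p(a\mid\mathcal F_t)$ with the following properties.*

*(i) For a constant $q_1$,*
$$p(a\mid\mathcal F_t)\le C\,O_m(z)^{q_1}\,r_m^{-d}\big(1+|a-u(z)|/r_m\big)^{-3d}.$$

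*(ii) For each $L\ge1$ there are $m(L)$ and $c(L)>0$ such that $p(a\mid\mathcal F_t)\ge c(L)r_m^{-d}$ whenever $m\ge m(L)$, $O_m(z)\le L$ and $|a-u(z)|\le Lr_m$.*

*Proof.* Use the chain for $z'$ started at $t$, with $\varrho=r_m$. Work under $\mathbb P(\cdot\mid E)$, where $E\in\mathcal F_t$ is any subset of $\{O_m(z)\le L\}$ of positive probability. For $s\in[t,t']$ we have $u(s,y)=U_t(s,y)+V_{t,\infty}(s,y)$.

Convolving the bound $O_m(z)\le L$ with $G$ gives
$$|U_t(s,y)-u(z)|\le CLr_m(1+|y-x'|/\rho_m).$$
For $s\ge s_1$ we have $s-t\asymp\rho_m^2$, so the same bound holds for $\rho_m|\nabla U_t|+\rho_m^2|\partial_sU_t|$. Use the first bound for $j=0$, the derivative bounds for $j\ge1$, and (5.3) for $V_{t,\infty}$. Since $\rho_j\le r_j$, we obtain
$$\|u(s,y)-u(s_j,x')\|_p\le C_pLr_mr_j\Big(1+\frac{|y-x'|}{\rho_m\rho_j}\Big)^2\qquad(s_j\le s\le s_{j+1}).$$
Thus (5.5) holds with $\kappa=(Lr_m)^\alpha$. Also $|X_0-u(z)/r_m|\le CL$.

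Because $E$ is arbitrary, the conclusions of Lemma 5 hold for the conditional law given $\mathcal F_t$, almost surely on $\{O_m(z)\le L\}$. To see this, apply them to a countable dense family of test functions.

For (i), take $\Lambda_0=1$, $w_j=(1+|X_{j+1}-X_j|)^{3d}$ and $\theta_j=Cr_j$. Then $\Lambda_\infty\ge(1+|X_\infty-X_0|)^{3d}$. Lemma 5(i) bounds the conditional density of $X_\infty$ by $CL^q(1+|a-X_0|)^{-3d}$. Recenter at $u(z)/r_m$, rescale, and let $L$ run through the integers. This gives (i) with $q_1=q+3d$.

For (ii), we have $g_0(a/r_m)\ge2c(L)>0$ when $|a-u(z)|\le Lr_m$. The error in Lemma 5(ii) is $C(Lr_m)^{\alpha/2}$, which is at most $c(L)$ for large $m$. ∎

### 5.4 Bad scales are rare

We now prove (C). Let $D$ have level $n$ and center $a$, and let $S\subset\{0,\dots,n\}$. Cover $T$ by at most $C/v_n$ sets $R$ as in Lemma 6. Fix one of them, and use the full chain for its base point $z_0$.

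For $L'\ge1$, define
$$N_j=\#\{m\in S:Y_j>L'2^{\eta|j-m|}\},\qquad w_j=\big(1+2^{-2\eta(n-j)}Y_j\big)^{2d}e^{4N_j}\qquad(0\le j\le n).$$
Take $L=C_1L'$, where $C_1\ge\sqrt d$ is a sufficiently large constant. By (5.4), if $z\in R$ is $m$-bad, then $Y_j>L'2^{\eta|j-m|}$ for some $j$. So $z$ is bad for at most $\sum_jN_j$ indices of $S$.

If also $u(z)\in D$, then (5.4) gives $|X_n-a|\le Cr_n\prod_j(1+2^{-2\eta(n-j)}Y_j)$. Consequently, the indicator that some point of $R$ realizes $E(D,S)$ is at most
$$Cr_n^d\,e^{-2|S|}\,\varphi_n(a)\prod_{j=0}^nw_j. \tag{5.6}$$

Since $N_j\le1+2\eta^{-1}\log_2Y_j$, we have $e^{4N_j}\le CY_j^C$. Moreover,
$$\mathbf 1_{\{N_j\ge1\}}\le\frac{Y_j}{L'}\sum_{m\in S}2^{-\eta|j-m|}.$$
It follows that, with $C$ independent of $L'$,
$$\|w_j-1\|_{2|\mathcal G_j}\le\theta_j:=C2^{-2\eta(n-j)}+\frac C{L'}\sum_{m\in S}2^{-\eta|j-m|},\qquad\sum_{j=0}^n\theta_j\le C+\frac{C|S|}{L'}.$$

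Remove $w_n$ from (5.6) by conditioning on $\mathcal G_n$, at the cost of a factor $1+\theta_n$. Then apply Lemma 5(i) with $\Lambda_0=1$, the factors $w_0,\dots,w_{n-1}$, and all later factors equal to $1$. The expectation of (5.6) is at most
$$Cr_n^d\exp(-2|S|+C|S|/L').$$
Fix $L'$ so large that this is at most $Cr_n^de^{-|S|}$. Summing over the sets $R$ proves **(C)**.

With $L$ now fixed, take $m_0=m(L)$. Proposition 7(ii) gives **(B)**. Proposition 3 then proves the upper bound in Theorem 1. ∎

## 6. The lower bound in Theorem 1

By Lemma 4, it remains to verify (D) and (E). We may shrink $T$, so assume that its time length is at most $1$.

### 6.1 Condition (D)

Fix $z=(t,x)$ in the interior of $T$. We show that there is $L_1$ such that, for all large $m$ and all $a\in\mathbb R^d$,
$$\mathbb P\{O_m(z)\le L_1,\ |u(z)-a|\le L_1r_m\}>0. \tag{6.1}$$
This suffices. Indeed, fix $m\ge m(L_1+1)$ large enough that $\Gamma_m(z)\subset T$. Proposition 7(ii) and (6.1) bound the density of $u(z')$ below on $B(a,r_m)$, uniformly in $z'\in\Gamma_m(z)$. Finitely many such balls cover $\mathbb B$.

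To prove (6.1), put $\varepsilon=\rho_m^2<t/2$. Choose $E_0\in\mathcal F_{t-\varepsilon}$ of probability at least $0.9$ on which $u(t-\varepsilon,x)$ is bounded. Set
$$e=\varepsilon^{-1}(a-u(t-\varepsilon,x))\mathbf 1_{E_0}.$$
For $\delta>0$, choose finitely many smooth functions $\chi_i\ge0$, supported in balls $B(y_i,\delta)$, whose sum is at most $1$ and equals $1$ on $B(x,1/\delta)$. Define
$$\Psi(s,y)=\mathbf 1_{(t-\varepsilon,t]}(s)\sum_i\chi_i(y)\,\sigma(u(s,y_i))^{-1}e.$$
Each $\chi_i$ is an admissible spatial shift of the noise, because $\int|\hat\chi_i(\xi)|^2|\xi|^{k-\beta}d\xi<\infty$. Its coefficient is bounded and predictable. Girsanov's theorem therefore gives a measure $\mathbb P_\delta\sim\mathbb P$, equal to $\mathbb P$ on $\mathcal F_{t-\varepsilon}$, under which $\widetilde W=W-\Psi\,ds\,dy$ is a noise with the original law.

Write $u=\tilde u+J$, where
$$J(s,\cdot)=\int_0^sG_{s-r}*(\sigma(u)\Psi)(r,\cdot)\,dr.$$
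The field $\tilde u$ is given by the mild formula with noise $\widetilde W$ and the bounded integrands $\sigma(u)$ and $b(u)$. So (5.3) and Lemma 6 apply to it under $\mathbb P_\delta$. Hence there is $L_1$, independent of $m$, $a$ and $\delta$, such that with $\mathbb P_\delta$-probability at least $0.9$,
$$\widetilde O_m(z)\le L_1-1,\qquad|\tilde u(z)-u(t-\varepsilon,x)|\le(L_1-1)r_m. \tag{6.2}$$
Here $\widetilde O_m$ is $O_m$ computed for $\tilde u$.

Now fix $m$ and $a$. The field $\sigma(u)\Psi$ is bounded uniformly in $\delta$. So $J$ is bounded and Lipschitz in space, and $u$ satisfies spatial Hölder moment bounds under $\mathbb P_\delta$, all uniformly in $\delta$. The definition of $\Psi$ then gives
$$\mathbb E_\delta|(\sigma(u)\Psi)(s,y)-e|\to0\qquad(\delta\to0)$$
for every $y$ and every $s\in(t-\varepsilon,t]$. By dominated convergence, $\mathbb E_\delta|J(t,y)-\varepsilon e|\to0$ for every $y$. The uniform bound and the uniform Lipschitz bound upgrade this to
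$$\mathbb E_\delta\sup_y\frac{|J(t,y)-\varepsilon e|}{1+|y-x|/\rho_m}\to0.$$
For small $\delta$, this supremum is at most $r_m/2$ with $\mathbb P_\delta$-probability at least $0.9$. That event, $E_0$ and (6.2) together imply the event in (6.1). Since $\mathbb P_\delta\sim\mathbb P$, this proves (6.1).

### 6.2 Condition (E)

By symmetry, and ignoring a null set, consider $z=(t,x)$ and $z'=(t',x')$ in $T$ with $t<t'$. Put $z''=(t,x')$, and choose $\ell$ with $z'\in\Gamma_\ell(z'')$.

Let $X_j$ and $X_j'$ be the full chains for $z$ and $z''$, with associated functions $\varphi_j$ and $\varphi_j'$. They use the same time slabs. Let $c_j$ be the correlation between matching coordinates of their two Gaussian slab integrals. The bound $G_s*f(y)\le C|y|^{-\beta}$ gives
$$0\le c_j\le C(\rho_j/|x-x'|)^\beta.$$
Fix $c_*>0$ so that $c_j\le1/2$ whenever $\rho_j\le c_*|x-x'|$. Let
$$m=\min\big(\ell,\ \inf\{j\ge0:\rho_j\le c_*|x-x'|\}\big).$$
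Then $|t-t'|^{1/2}+|x-x'|\le C\rho_m$. So the pairs with a given $m$ have measure at most $Cv_m$. We take these sets as the $P_m$, merging the finitely many with $m<m_0$ into $P_{m_0}$.

Apply Lemma 6 at $z''$ with $n=\infty$. Take $\Lambda_0=1$ and
$$w_j=\Big(1+\big(2^{-2\eta|j-m|}+2^{-2\eta|j-\ell|}\big)Y_j\Big)^{q_1+3d}.$$
These weights satisfy (c) with $\Theta\le C$, so $\|\Lambda_j\|_2\le C$.

Let $p(\cdot\mid\mathcal F_t)$ be the conditional density of $u(z')$. We have $|u(z)-u(z'')|\le Cr_mO_m(z'')$ and $r_\ell\le r_m$. Proposition 7(i), followed by (5.4), therefore gives
$$\begin{aligned}\Big(1+\frac{|a'-u(z)|}{r_m}\Big)^dp(a'\mid\mathcal F_t)&\le C\,O_m(z'')^dO_\ell(z'')^{q_1}\,r_\ell^{-d}\Big(1+\frac{|a'-u(z'')|}{r_\ell}\Big)^{-2d}\\&\le C\Lambda_\infty\varphi_\ell'(a').\end{aligned} \tag{6.3}$$
We now apply Lemma 5(i) on three ranges of scales.

*From $0$ to $m$.* The chain $X_j$ gives $\sup_a\mathbb E[\Lambda_m\varphi_m(a)]\le C$. Hence
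$$\sup_{a,a'}\mathbb E[\Lambda_m\varphi_m(a)\varphi_m'(a')]\le Cr_m^{-d}.$$

*From $m$ to $\ell$.* If $m<\ell$, use the $2d$-dimensional chain $(X_j,X_j')_{j\ge m}$, with Gaussian increments $(\xi_j,\xi_j')$ and matrices
$$c_0t^H\begin{pmatrix}\sigma_j\sigma_j^{\mathsf T}&c_j\sigma_j\sigma_j'^{\mathsf T}\\c_j\sigma_j'\sigma_j^{\mathsf T}&\sigma_j'\sigma_j'^{\mathsf T}\end{pmatrix}.$$
These are uniformly elliptic because $c_j\le1/2$. Condition (b) holds after adding $C(c_j+c_{j+1})$ to $\theta_j$, and $\sum_{j\ge m}c_j\le C$. Therefore
$$\sup_{a,a'}\mathbb E[\Lambda_\ell\varphi_\ell(a)\varphi_\ell'(a')]\le Cr_m^{-d}.$$
If $m=\ell$, this is the previous bound.

*From $\ell$ to $\infty$.* Fix $a'$. Use the chain $(X_j)_{j\ge\ell}$ with weights $\Lambda_j\varphi_\ell'(a')$. The initial weight has $L^2$ norm at most $Cr_\ell^{-d}$, which is offset by the factor $r_\ell^d$ in Lemma 5(i). So the measure $\mathbb E[\Lambda_\infty\varphi_\ell'(a');u(z)\in da]$ has a density at most $Cr_m^{-d}$.

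Combining this with (6.3), we obtain, for all Borel sets $B$ and $B'$,
$$\mathbb E\Big[\Big(1+\frac{|u(z)-u(z')|}{r_m}\Big)^d;\ u(z)\in B,\ u(z')\in B'\Big]\le Cr_m^{-d}|B|\,|B'|.$$
Thus $(u(z),u(z'))$ has a density at most $C(r_m+|a-a'|)^{-d}$. This is (E), and the proof of Theorem 1 is complete. ∎

## References

- [BLX] H. Biermé, C. Lacaux, Y. Xiao, Hitting probabilities and the Hausdorff dimension of the inverse images of anisotropic Gaussian random fields, *Bull. London Math. Soc.* 41 (2009).
- [BP] I. Benjamini, Y. Peres, Random walks on a tree and capacity in the interval, *Ann. Inst. H. Poincaré Probab. Statist.* 28 (1992).
- [D] R. C. Dalang, Extending martingale measure stochastic integral with applications to spatially homogeneous SPDEs, *Electron. J. Probab.* 4 (1999).
- [DKN1] R. C. Dalang, D. Khoshnevisan, E. Nualart, Hitting probabilities for systems of non-linear stochastic heat equations with additive noise, *ALEA* 3 (2007).
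- [DKN2] Same authors, Hitting probabilities for systems of non-linear stochastic heat equations with multiplicative noise, *Probab. Theory Related Fields* 144 (2009).
- [DKN3] Same authors, Hitting probabilities for systems of non-linear stochastic heat equations in spatial dimension $k\ge1$, arXiv:1206.7003.
- [DMX1] R. C. Dalang, C. Mueller, Y. Xiao, Polarity of points for Gaussian random fields, *Ann. Probab.* 45 (2017).
- [DMX2] Same authors, Polarity of almost all points for systems of nonlinear stochastic heat equations in the critical dimension, *Ann. Probab.* 49 (2021).
- [DN] R. C. Dalang, E. Nualart, Potential theory for hyperbolic SPDEs, *Ann. Probab.* 32 (2004).
- [DNP] R. C. Dalang, D. Nualart, F. Pu, Sharp upper bounds on hitting probabilities for the solution to the stochastic heat equation on the line, arXiv:2508.11859.
- [DP1] R. C. Dalang, F. Pu, Optimal lower bounds on hitting probabilities for non-linear systems of stochastic fractional heat equations, arXiv:1810.05386.
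- [DP2] Same authors, Optimal lower bounds on hitting probabilities for stochastic heat equations in spatial dimension $k\ge1$, arXiv:1811.12757.
- [FP] N. Fournier, J. Printems, Absolute continuity for some one-dimensional processes, *Bernoulli* 16 (2010).
- [HLX] Y. Hakiki, C. Y. Lee, Y. Xiao, Polarity of points for Gaussian random fields in critical dimension, arXiv:2604.08129.
- [KH] A. Kohatsu-Higa, Lower bounds for densities of uniformly elliptic random variables on Wiener space, *Probab. Theory Related Fields* 126 (2003).
- [KS] D. Khoshnevisan, Z. Shi, Brownian sheet and capacity, *Ann. Probab.* 27 (1999).
- [LX] C. Y. Lee, Y. Xiao, Polarity of points for systems of nonlinear stochastic heat equations in the critical dimension, arXiv:2305.18853.
- [MT] C. Mueller, R. Tribe, Hitting properties of a random string, *Electron. J. Probab.* 7 (2002).
- [NQ] E. Nualart, L. Quer-Sardanyons, Gaussian estimates for the density of the non-linear stochastic heat equation in any space dimension, arXiv:1010.2155.
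- [PP] R. Pemantle, Y. Peres, Galton–Watson trees with the same mean have the same polar sets, *Ann. Probab.* 23 (1995).
- [T] M. Talagrand, Hausdorff measure of trajectories of multiparameter fractional Brownian motion, *Ann. Probab.* 23 (1995).
- [X] Y. Xiao, Hitting probabilities and polar sets for fractional Brownian motion, *Stochastics Stochastics Rep.* 66 (1999).
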